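\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{enumerate}

\newtheorem{defin}{{\bf Definition}}[section]
\newtheorem{thm}[defin]{{\bf Theorem}}
\newtheorem{lem}[defin]{{\bf Lemma}}
\newtheorem{prop}[defin]{{\bf Proposition}}

\newcommand{\age}{\mathrm{Age}}
\newcommand{\m}[1]{\mathbf{#1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Optimal Ramsey bounds for homogeneous directed graphs]{Optimal Ramsey bounds for expansions of homogeneous directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jasi\'nski, Laflamme, Nguyen Van Th\'e and Woodrow showed that every homogeneous directed graph has a precompact Ramsey expansion. We determine how large the Ramsey witnesses must be for the generic tournament, the generic directed graph, the circular directed graphs and all the infinite imprimitive ones, the semigeneric included. When a $k$-element structure is coloured, $k\geq 3$, and an $n$-element structure is sought, a tower of height $k$ with $O(n)$ on top suffices. For four or more colours this is optimal up to the constant.

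The proof transfers Ramsey statements from sets to randomly labelled structures at polynomial cost, whatever the number of colours. It also gives the optimal tower height in the Abramson--Harrington theorem, for every finite language and every coloured structure, with a random structure as witness.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Kechris, Pestov and Todor\v{c}evi\'c \cite{KPT}, extended in \cite{NVT}, the universal minimal flow of the automorphism group of a homogeneous structure can be read off a suitable Ramsey expansion. Jasi\'nski, Laflamme, Nguyen Van Th\'e and Woodrow \cite{JLNW} provided such an expansion $\m F^*$ for each homogeneous directed graph $\m F$ in Cherlin's classification \cite{C}. The corresponding statement for all homogeneous structures in finite relational languages has recently been refuted \cite{X}.

The theorem of \cite{JLNW} is qualitative. Its proof iterates product Ramsey theorems and the partite construction, and the resulting witnesses are very large. This paper shows that, for most of Cherlin's families, the structural Ramsey theorem costs essentially no more than Ramsey's theorem for sets.

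We fix notation. Put $[m]=\{0,\ldots,m-1\}$, $t_1(x)=x$ and $t_{i+1}(x)=2^{t_i(x)}$. Logarithms are in base $2$. We write
\[ \m C\rightarrow(\m B)^{\m A}_r \]
if every $r$-colouring of the copies of $\m A$ in $\m C$ is constant on those inside some copy of $\m B$. For a class $\K$ of finite linearly ordered structures, $R_{\K}(k,n;r)$ is the least $N$ such that, for all $\m A,\m B\in\K$ with $|A|=k$ and $|B|\leq n$, some $\m C\in\K$ with $|C|\leq N$ satisfies this relation. For plain linear orders this is the classical Ramsey number $R_k(n;r)$. By theorems of Erd\H{o}s--Rado and Erd\H{o}s--Hajnal (see \cite[Section 4.7]{GRS}), for fixed $k\geq3$ and large $n$,
\begin{equation}\label{eq:classical}
R_k(n;r)\leq t_k(c_{k,r}n) \qquad\text{and}\qquad R_k(n;4)\geq t_k(c'_kn),
\end{equation}
with positive constants $c_{k,r}$ and $c'_k$. The families in the next statement are recalled in Section \ref{section:list}.

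\begin{thm}\label{thm:main}
Let $\m F$ be the generic directed graph, or an infinite member of one of the families 1--7, and let $\K=\age(\m F^*)$. For all $k\geq3$ and $r\geq2$ there is $c$ such that
\[ R_k(n;r)\leq R_{\K}(k,n;r)\leq t_k(cn)\qquad\text{for all } n\geq k. \]
In particular $R_{\K}(k,n;r)=t_k(\Theta(n))$ when $r\geq4$. For $k=2$ the same inequalities hold with upper bound $2^{cn^2}$.
\end{thm}

Behind this lies a result for arbitrary ordered structures. A colouring of the copies of a $k$-element ordered structure is \emph{canonical} if, for some $S\subseteq[k]$, two copies have the same colour exactly when their $i$th elements agree for all $i\in S$. Let $ER_k(n)$ be the least $R$ such that each colouring of the $k$-subsets of $[R]$, with any number of colours, is canonical on some $n$-set. Shelah \cite{Sh} proved that $ER_k(n)\leq t_k(n^{O_k(1)})$.

\begin{thm}\label{thm:random}
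Let $L$ be a finite relational language with arities at most $a$, where $a\geq1$, and let $k\geq1$. There is $c=c(L,k)$ with the following property. Let $n\geq k$, $r\geq2$ and
\[ N\geq\big(2^{n^a}R^n\big)^c, \]
and let $\m C$ be a uniformly random $L$-structure on $[N]$, with the natural order. Then, with probability at least $1-2^{-N^{1/3}}$, the following holds for all ordered $L$-structures $\m A$ and $\m B$ of sizes $k$ and $n$.
\begin{enumerate}
\item[i)] If $R=R_k(n;r)$, then $\m C\rightarrow(\m B)^{\m A}_r$.
\item[ii)] If $R=ER_k(n)$, then every colouring of the copies of $\m A$ in $\m C$ is canonical inside some copy of $\m B$.
\end{enumerate}
\end{thm}

The existence of a witness in i) is the theorem of Abramson--Harrington \cite{AH} and Ne\v set\v ril--R\"odl \cite{NR}. For canonical theorems of type ii), see \cite{PV}. By \eqref{eq:classical}, the bound in i) is $t_k(O(n))$ for $k\geq3$.

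The closest quantitative result is due to Conlon, Dellamonica, La Fleur, R\"odl and Schacht \cite{CDLRS}. They obtained $t_k(O(n))$ for induced Ramsey numbers of $k$-uniform hypergraphs, where $\m A$ is a single edge. For edges of graphs the optimal exponential bound is in \cite{ACDFM}. In these results the coloured objects are the independent random choices that make up the host. This fails as soon as $k$ exceeds the arity, since a colouring then carries far more information than the host does. Already for triangles in graphs, a double exponential bound was conjectured in \cite{CDLRS}, and Basu, R\"odl and Sales \cite{BRS} obtained bounds of fixed height for special graphs $\m B$. That conjecture is a special case of Theorem \ref{thm:random}.

Our strategy is to regard a colouring of a random host as a finite exchangeable array, and to simulate this array face by face, as in the theorem of Aldous and Hoover \cite{Al,Ho}. Sampling extra vertices to obtain approximate conditional independence is a known device, see Tao \cite{Ta} and, for the entropy form, Raghavendra and Tan \cite{RT}. Finite decompositions of arrays are studied in \cite{DTV}. The point here is that the simulation uses only polynomially many bits per face. These are too few to predict the labels of the host, so the simulation can be run for all labels at once.

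We do not obtain the optimal bound for the whole classification. The directed graphs that are left out are listed in Section \ref{section:conclusion}.

\section{Homogeneous Directed Graphs}\label{section:list}

We number Cherlin's families as in \cite{JLNW}. Below, $\m T$ is a homogeneous tournament.
\begin{enumerate}
\item[1.] The edgeless graphs $I_m$, $m\leq\omega$.
\item[2.] The tournaments $C_3$, $\mathbb Q$, $\m S(2)$ and the generic tournament $T^\omega$.
\item[3.] The compositions $\m T[I_m]$ and $I_m[\m T]$, $m\leq\omega$.
\item[4.] The double covers $\hat{\m T}$.
\item[5.] The generic complete $m$-partite directed graphs $m*I_\omega$, $m\leq\omega$.
\item[6.] The semigeneric directed graph.
\item[7.] The circular directed graph $\m S(3)$.
\item[8--9.] The generic partial order $\mathcal P$ and its twisted version $\mathcal P(3)$.
\item[10--11.] The generic directed graphs omitting $I_{m+1}$, or omitting a set $\mathcal T$ of tournaments. The case $\mathcal T=\emptyset$ is \emph{the generic directed graph}.
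\end{enumerate}
Each $\m F^*$ is linearly ordered and has finitely many relations, all unary or binary. We describe its age when it is needed. For $I_\omega[C_3]$ we use the lexicographic order, as for the other graphs $I_\omega[\m T]$.

The lower bound in Theorem \ref{thm:main} is immediate. By Ramsey's theorem, $\m F^*$ has an infinite subset in which any two finite substructures of equal size are isomorphic. Take $\m A$ and $\m B$ of sizes $k$ and $n$ inside it. If $|C|<R_k(n;r)$, then some $r$-colouring of the $k$-subsets of $C$ has no monochromatic $n$-set, and so $\m C$ is not a witness.

For the upper bounds we pass between classes as follows.

\begin{lem}\label{lem:retract}
Let $\Phi:\K\to\K'$ and $\Psi:\K'\to\K$ be maps that preserve underlying sets and embeddings, with $\Psi\Phi=\mathrm{id}$. Then $R_{\K}(k,n;r)\leq R_{\K'}(k,n;r)$.
\end{lem}

\begin{proof}
Suppose that $\m C\rightarrow(\Phi\m B)^{\Phi\m A}_r$, and colour the copies of $\m A$ in $\Psi\m C$. This colours every copy of $\Phi\m A$ in $\m C$, so we find a monochromatic copy of $\Phi\m B$. In $\Psi\m C$ it is a copy of $\m B$. It is monochromatic there too, because every copy of $\m A$ in $\m B$ is a copy of $\Phi\m A$ in $\Phi\m B$.
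\end{proof}

\section{A Ramsey Lemma for Random Labellings}\label{section:lemma}

Fix a finite set $I$, integers $1\leq K\leq n\leq|I|$, and non-empty finite sets of \emph{labels} $\Sigma_1,\ldots,\Sigma_K$. For $J\subseteq I$ put
\[ D(J)=\{\sigma\subseteq J: 1\leq|\sigma|\leq K\}. \]

\begin{defin}
A \emph{pattern} is a pair $P=(J,\lambda)$, where $J\subseteq I$, $|J|\leq n$, and $\lambda(\sigma)\in\Sigma_{|\sigma|}$ for each $\sigma\in D(J)$. It is a \emph{face} if $1\leq|J|\leq K$. The restriction of $P$ to $\sigma\subseteq J$ is written $P|\sigma$.

A set $v\subseteq I\times[N]$ is a \emph{transversal over $J$} if it projects bijectively onto $J$. Its part over $\sigma\subseteq J$ is written $v|\sigma$. A \emph{host of order $N$} gives a label $G(e)\in\Sigma_{|e|}$ to every transversal $e$ with $1\leq|e|\leq K$. A transversal $v$ over $J$ \emph{realizes} $(J,\lambda)$ if $G(v|\sigma)=\lambda(\sigma)$ for all $\sigma\in D(J)$.
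\end{defin}

Let $P=(J,\lambda)$. A colouring $\psi$ of the faces induces an equivalence relation on $D(J)$, namely $\psi(P|\sigma)=\psi(P|\sigma')$. Likewise, a colouring $\chi$ of the transversals and a realization $v$ of $P$ induce the relation $\chi(v|\sigma)=\chi(v|\sigma')$.

\begin{defin}
A \emph{target} assigns to each pattern $P=(J,\lambda)$ a set $\E_P$, possibly empty, of equivalence relations on $D(J)$. Let $2\leq r\leq\omega$. The target is \emph{$r$-unavoidable} if every $r$-colouring of the faces induces a member of $\E_P$ for some $P$. A host is \emph{good} if every $r$-colouring of its transversals induces a member of $\E_P$ on some realization of some $P$.
\end{defin}

Let $M\geq2$ be an integer that is at least the number of patterns. Then $M$ also bounds $K$, $|I|$, $|D(I)|$ and every $|\Sigma_j|$.

\begin{thm}\label{thm:transfer}
There is $c=c(K)$ such that, for every $r$-unavoidable target and every $N\geq M^c$, a uniformly random host of order $N$ is good with probability greater than $1-2^{-\sqrt N}$.
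\end{thm}

We write $\Ent$ for Shannon entropy. Distances between laws are total variation distances. We use Pinsker's inequality in the weak form that the distance is at most the square root of the relative entropy.

A \emph{$j$-array on $V$ with $b$ bits} is a family of random variables $X_e$, indexed by the transversals $e\subseteq I\times V$ with $0\leq|e|\leq j$, such that each $X_e$ takes at most $2^b$ values and the joint law is invariant under permuting each part $\{i\}\times V$ separately. We assume that $0\in V$ and abbreviate $X_{\sigma\times\{0\}}$ to $X_\sigma$. The family $(X_\sigma)_{|\sigma|\leq j}$ is the \emph{diagonal} of $X$.

Given $Z\subseteq V\smallsetminus\{0\}$, define a $(j-1)$-array $X'$ on $V\smallsetminus Z$ by
\[ X'_e=\big(X_f: f\subseteq e\cup(I\times Z)\text{ a transversal},\ |f|\leq j\big). \]
The entries of this tuple are indexed by replacing each point of $e$ by its first coordinate, so that $X'$ is again invariant. Note that $X_e$ is one of the entries of $X'_e$. If $|Z|<\ell$, then $X'$ has at most $b(M\ell)^K$ bits. For $|\sigma|=j$, let
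\[ \partial_\sigma=(X'_\tau:\tau\subseteq\sigma,\ |\tau|=j-1). \]

\begin{lem}\label{lem:step}
Let $1\leq j\leq K$, and let $X$ be a $j$-array on $V$ with $b$ bits, where $|V|>\ell\geq1$. There is $Z$ with $|Z|<\ell$ for which the following holds. Keep the diagonal of $X'$, and resample the variables $X_\sigma$, $|\sigma|=j$, independently, each from its conditional law given $\partial_\sigma$. This changes the joint law of the diagonal of $X'$ and $(X_\sigma)_{|\sigma|=j}$ by at most $\sqrt{Mb/\ell}$.
\end{lem}

\begin{proof}
We may assume that $\{0,\ldots,\ell\}\subseteq V$. Put $Z_s=\{1,\ldots,s\}$ and, for $|\sigma|=j$,
\[ h_\sigma(s)=\Ent\big(X_\sigma \bigm| X_f : f\subseteq(\sigma\times\{0\})\cup(I\times Z_s),\ f\neq\sigma\times\{0\}\big). \]
These numbers lie in $[0,b]$. By telescoping, there is $s<\ell$ with
\[ \sum_{|\sigma|=j}\big(h_\sigma(s)-h_\sigma(s+1)\big)\leq Mb/\ell. \]
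Take $Z=Z_s$. A transversal $f\neq\sigma\times\{0\}$ of size at most $j$ misses a point of $\sigma\times\{0\}$, so $h_\sigma(s)=\Ent(X_\sigma\mid\partial_\sigma)$.

Let $\Delta$ be the diagonal of $X'$, and fix $\sigma$. Both $\Delta$ and the variables $X_{\sigma'}$ with $\sigma'\neq\sigma$ are functions of the $X_f$ with $f\subseteq I\times(\{0\}\cup Z_s)$ and $f\neq\sigma\times\{0\}$. Exchange $(i,0)$ and $(i,s+1)$ for every $i\notin\sigma$. This fixes $\sigma\times\{0\}$, and it sends each such $f$ to a set that occurs in the definition of $h_\sigma(s+1)$. By invariance,
\[ \Ent\big(X_\sigma\bigm|\Delta,(X_{\sigma'})_{\sigma'\neq\sigma}\big)\geq h_\sigma(s+1). \]
By the chain rule, the relative entropy of the true law with respect to the resampled law is therefore
\[ \sum_{|\sigma|=j}\Ent(X_\sigma\mid\partial_\sigma)-\Ent\big((X_\sigma)_{|\sigma|=j}\bigm|\Delta\big)\leq\sum_{|\sigma|=j}\big(h_\sigma(s)-h_\sigma(s+1)\big). \]
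Pinsker's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Suppose that the hosts which are not good have probability at least $2^{-\sqrt N}$. We construct a colouring of the faces that avoids the target. Put $\eps=M^{-9}$.

\medskip\noindent\emph{Step 1: the array.}
For each bad host fix a colouring showing that it is bad. Choose a bad host uniformly at random, and apply an independent uniform permutation of each part to the host and to its colouring. Call the result $(G,\chi)$. The host $G$ is still uniform among the bad hosts, and $\chi$ still shows that it is bad.

If $r\leq M^7$, let $g$ be the identity on $[r]$. Otherwise let $g$ be an independent, uniformly random map from the set of colours to $[M^7]$. Put
\[ X^K_e=\big(G(e),g(\chi(e))\big), \]
and let $X^K_\emptyset$ be constant. This is a $K$-array on $[N]$ with $b_K=8M$ bits.

For $j=K,\ldots,1$, apply Lemma \ref{lem:step} to $X^j$ with $\ell_j=M^{19}b_j$, so that the error is at most $\eps$. Call the resulting array $X^{j-1}$. It has at most $b_{j-1}=b_j(M\ell_j)^K$ bits. All the $b_j$ and $\ell_j$ are bounded by a power of $M$ whose exponent depends only on $K$. We can thus choose $c(K)$ so that
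\begin{equation}\label{eq:N}
\ell_1+\cdots+\ell_K<N/2\qquad\text{and}\qquad \sqrt N+Kb_0\leq\eps^2N/2 .
\end{equation}

For $|\sigma|=j\leq K$ put $Y_\sigma=X^j_\sigma$. If $j\geq1$, then $Y_\sigma$ contains $X^K_\sigma$ as an entry, so any value of $Y_\sigma$ has a \emph{label} and a \emph{colour}. Its \emph{boundary} is
\[ \partial_\sigma=(Y_\tau:\tau\subseteq\sigma,\ |\tau|=j-1). \]
Let $\kappa_\sigma(\cdot\mid\partial)$ be the law of $Y_\sigma$ given $\partial_\sigma=\partial$, chosen arbitrarily when $\partial$ has probability $0$.

\medskip\noindent\emph{Step 2: the simulation.}
Sample $\tilde Y_\emptyset$ from the law of $Y_\emptyset$. Then, for $j=1,\ldots,K$, sample the variables $\tilde Y_\sigma$ with $|\sigma|=j$ independently from $\kappa_\sigma(\cdot\mid\tilde\partial_\sigma)$, where $\tilde\partial_\sigma$ is the boundary already sampled.

Let $U_j$ consist of the $Y_\sigma$ with $|\sigma|=j$, together with the labels and colours of the $Y_\tau$ with $1\leq|\tau|<j$. Define $\tilde U_j$ in the same way. Then
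\begin{equation}\label{eq:sim}
\text{the laws of $U_j$ and $\tilde U_j$ are within $j\eps$ of each other.}
\end{equation}
This is clear for $j=0$. For $j\geq1$, the variable $U_{j-1}$ is a function of the diagonal of $X^{j-1}$. By Lemma \ref{lem:step}, the law of $U_j$ is thus within $\eps$ of the law obtained from $U_{j-1}$ by applying the kernels $\kappa_\sigma$ independently. The same operation turns $\tilde U_{j-1}$ into $\tilde U_j$, and it does not increase distances. So \eqref{eq:sim} follows by induction.

\medskip\noindent\emph{Step 3: boundaries do not predict labels.}
Fix $\sigma$ with $|\sigma|=j\geq1$. By \eqref{eq:N}, $X^{j-1}$ is an array on a set $V$ of size $T\geq N/2$. Consider the $T^j$ transversals $e\subseteq I\times V$ over $\sigma$, with boundaries
\[ \partial_e=(X^{j-1}_f: f\subseteq e,\ |f|=j-1). \]
The pairs $(G(e),\partial_e)$ all have the same law.

The host $G$ is a uniform host conditioned on an event of probability at least $2^{-\sqrt N}$. Hence these $T^j$ labels have joint entropy at least $T^j\log|\Sigma_j|-\sqrt N$. On the other hand, the boundaries $\partial_e$ involve only $jT^{j-1}$ variables in all, each with at most $b_0$ bits. It follows that
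\begin{align*}
T^j\,\Ent\big(G(\sigma\times\{0\})\bigm|\partial_\sigma\big)&\geq\Ent\big((G(e))_e\bigm|(\partial_e)_e\big)\\
&\geq T^j\log|\Sigma_j|-\sqrt N-jT^{j-1}b_0 .
\end{align*}
By \eqref{eq:N}, the conditional entropy of the label is at least $\log|\Sigma_j|-\eps^2$. By the inequalities of Pinsker and Jensen, the expected distance from the conditional law of the label to the uniform law is at most $\eps$.

Call a value $\partial$ of the boundary \emph{skewed} if some label has probability less than $(1-\frac1{2M})/|\Sigma_j|$ under $\kappa_\sigma(\cdot\mid\partial)$. For such $\partial$ the distance above is at least $1/(2M^2)$. Markov's inequality and \eqref{eq:sim} give
\begin{equation}\label{eq:skew}
\Pr(\tilde\partial_\sigma\text{ is skewed})\leq2M^2\eps+K\eps\leq3M^2\eps .
\end{equation}

\medskip\noindent\emph{Step 4: all labels at once.}
We now sample one variable $\hat Y_F$ for each face $F$, in order of size. Start with $\hat Y_\emptyset$, distributed as $Y_\emptyset$. For $F=(\sigma,\lambda)$, let
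\[ \hat\partial_F=(\hat Y_{F|\tau}:\tau\subseteq\sigma,\ |\tau|=|\sigma|-1). \]
If $\hat\partial_F$ is not skewed, sample $\hat Y_F$ from $\kappa_\sigma(\cdot\mid\hat\partial_F)$ conditioned on the label being $\lambda(\sigma)$, using fresh randomness. If it is skewed, give $\hat Y_F$ any value. Let $\psi(F)$ be the colour of $\hat Y_F$. Then $\psi$ is a random colouring of the faces with at most $r$ colours.

Fix a pattern $P=(J,\lambda)$, and list $\emptyset$ and the members of $D(J)$ in order of size. We compare the sequences $(\hat Y_{P|\sigma})_\sigma$ and $(\tilde Y_\sigma)_\sigma$. Consider an initial segment of values in which no term has a skewed boundary. If it has positive probability for the first sequence, then its labels agree with $\lambda$. Moreover, that probability exceeds its probability for the second sequence by a factor of at most
\[ \Big(1-\frac1{2M}\Big)^{-M}\prod_{\sigma\in D(J)}|\Sigma_{|\sigma|}|\leq2M. \]
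Here we used that the product is the number of patterns on $J$.

Apply this to the segment preceding the first term with a skewed boundary. By \eqref{eq:skew}, the first sequence meets a skewed boundary with probability at most $M\cdot2M\cdot3M^2\eps=6M^4\eps$.

Next, let $\Omega$ be the event that the labels on $D(J)$ agree with $\lambda$ and the colours induce a member of $\E_P$. For the true variables $Y_\sigma$, the event $\Omega$ forces $g$ to identify two different colours $\chi(\sigma\times\{0\})$ with $\sigma\in D(J)$, by the choice of $\chi$. So it has probability at most $M^2/M^7$. By \eqref{eq:sim}, its probability for the variables $\tilde Y_\sigma$ is at most $M^{-5}+M\eps$. Altogether,
\[ \Pr(\psi\text{ induces a member of }\E_P)\leq6M^4\eps+2M(M^{-5}+M\eps). \]
The sum of these bounds over all patterns is at most
\[ 6M^{-4}+2M^{-3}+2M^{-6}<1. \]
Hence some outcome $\psi$ avoids the target, which is a contradiction.
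\end{proof}

\section{Ordered Structures}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Let $I=[R]$ and $K=\min(n,\max(k,a))$. Let $\Sigma_j$ be the set of ways to interpret the symbols of $L$ on the tuples whose set of entries is exactly $[j]$. Using the order on $I$, we identify a pattern on $J$ with an ordered $L$-structure on $J$. We may take
\[ M=(R+1)^n2^{|L|n^a}\leq\big(2^{n^a}R^n\big)^{|L|+1}. \]
Inside $[N]$ choose $R$ consecutive intervals of length $N'=\lfloor N/R\rfloor$, and identify their union with $I\times[N']$. The structure $\m C$ induces a uniformly random host of order $N'$, and a realization of a pattern is a copy of it in $\m C$.

Fix $\m A$ and $\m B$. For i), define a target as follows. If $P\cong\m B$, let $\E_P$ consist of the relations under which all the sets that support a copy of $\m A$ in $P$ are equivalent. For other patterns let $\E_P=\emptyset$.

This target is $r$-unavoidable. Indeed, given a colouring $\psi$ of the faces, colour each $k$-set $\sigma\subseteq I$ by the value of $\psi$ on the unique face on $\sigma$ that is isomorphic to $\m A$. There is a monochromatic $n$-set $J$, and the pattern on $J$ isomorphic to $\m B$ is as required.

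A colouring of the copies of $\m A$ in $\m C$ gives a colouring of the transversals, by assigning colour $0$ to those that are not copies of $\m A$. If the host is good, we therefore get $\m C\rightarrow(\m B)^{\m A}_r$.

For ii), use $\omega$ colours. When $P\cong\m B$, let $\E_P$ consist of the relations that are canonical on the copies of $\m A$ in $P$. The same argument applies, by the definition of $ER_k(n)$.

There are at most $M^2$ pairs $(\m A,\m B)$ up to isomorphism. If $c$ is large enough, Theorem \ref{thm:transfer} applies to $N'$ and bounds the probability of failure by $M^22^{-\sqrt{N'}}\leq2^{-N^{1/3}}$.
\end{proof}

\section{Convex Partitions}

A \emph{convex partition} is a finite linear order with an equivalence relation whose classes are intervals. For such a structure $\m A$, let $A^\sharp$ be the set of its points and its classes. An embedding $\m A\to\m B$ induces an injection $A^\sharp\to B^\sharp$. In particular we regard $S^\sharp$ as a subset of $A^\sharp$ when $S\subseteq A$.

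For a non-empty finite set $\Sigma$, let $\Q_\Sigma$ be the class of convex partitions $\m A$ in which every subset of $A^\sharp$ of size $1$ or $2$ has a label in $\Sigma$. Embeddings must preserve the labels.

Treating the classes as additional points in Theorem \ref{thm:random} could double the height of the tower. We avoid this by first treating the unlabelled case. The proof combines dependent random choice \cite{FS} with the argument of Erd\H{o}s and Rado.

\begin{lem}\label{lem:base}
Fix $k\geq1$ and $r\geq2$. If $\m A$ and $\m B$ are convex partitions with $|A|=k$ and $|B|\leq n$, there is a convex partition $\m W\rightarrow(\m B)^{\m A}_r$ with at most $t_{\max(k,2)}(O(n))$ points.
\end{lem}

\begin{proof}
Let $\m Q_m$ be $[m]\times[m]$, ordered lexicographically, with the rows as classes. It contains every convex partition with at most $m$ points. If $k=1$, take $\m Q_{rn}$. If $\m A$ consists of two equivalent points, take $rn$ classes of size $R_2(n;r)\leq r^{rn}$.

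Suppose that $\m A$ consists of two inequivalent points. We use $\m Q_m$ with $m=6rn(2r)^{2rn}$. For each colour $\gamma$ we build a copy of $\m B$, one class at a time. We maintain a set $U$ of candidates, initially all points. The candidates lie in rows after all chosen points, and each is joined in colour $\gamma$ to every point chosen for $\gamma$.

Assume that $|U|\geq6rnm$. Discard the rows with fewer than $2rn$ candidates, and let $X$ be the set of candidates in the first remaining row. At least $|U|/2$ candidates lie in later rows. Hence, for some colour $\gamma$, at least $|U|/(2r)$ of them are joined in colour $\gamma$ to at least $|X|/r$ points of $X$. Let $d$ be the size of the next class needed for $\gamma$. Each of these candidates is joined in colour $\gamma$ to all of a random $d$-subset of $X$ with probability at least
\[ \Big(\frac{|X|/r-n}{|X|}\Big)^d\geq(2r)^{-d}. \]
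So we can choose the next class for $\gamma$ and keep at least $|U|(2r)^{-2d}$ candidates. As long as no copy is complete, fewer than $rn$ points have been chosen, and thus $|U|\geq m^2(2r)^{-2rn}=6rnm$. The process therefore completes a monochromatic copy of $\m B$.

Now let $k\geq3$, and let $\m A'$ be $\m A$ without its last point. By induction, $\m Q_m\rightarrow(\m B)^{\m A'}_r$ for some $m\leq t_{k-1}(O(n))$. Put
\[ p=m^2,\qquad s=r^{p^k},\qquad m'=2(2s)^p+1. \]
Colour the copies of $\m A$ in $\m Q_{m'}$. We choose the points of a copy of $\m Q_m$ in increasing order. We maintain a current row and at least $u$ later rows, each containing at least $u$ candidates, all of which come after the chosen points. Initially $u=m'-1$.

At each step, choose the first candidate $x$ of the current row. If $m$ points have already been chosen in that row, first discard it and make the next row current. To each remaining candidate $y$ attach the list of colours of those copies $S\cup\{y\}$ of $\m A$ in which $S$ consists of chosen points and ends with $x$. Which sets $S$ occur depends only on whether $y$ lies in the row of $x$. In either case there are at most $s$ possible lists. In each row keep the candidates with the most frequent list, and among the later rows keep those that have the most frequent of these lists. This replaces $u$ by at least $u/(2s)$, so all $p$ steps can be carried out.

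In the resulting copy of $\m Q_m$, the colour of a copy of $\m A$ depends only on its first $k-1$ points. Give each copy of $\m A'$ this colour, or colour $0$ if it has no such extension. A monochromatic copy of $\m B$ for the new colouring is monochromatic for the original one. Finally, $(m')^2\leq2^{m^{O(1)}}\leq t_k(O(n))$.
\end{proof}

\begin{prop}\label{prop:convex}
For fixed $\Sigma$, $k$ and $r$, the number $R_{\Q_\Sigma}(k,n;r)$ is at most $t_k(O(n))$ if $k\geq3$, and at most $2^{O(n^2)}$ if $k\leq2$.
\end{prop}

\begin{proof}
Let $\m A,\m B\in\Q_\Sigma$. We may assume that $\m A$ embeds in $\m B$. Apply Lemma \ref{lem:base} to the underlying convex partitions to obtain $\m W$. We use Theorem \ref{thm:transfer} with $I=W^\sharp$, with $K=|A^\sharp|\leq2k$, and with patterns on at most $|B^\sharp|\leq2n$ points. Put $\Sigma_1=\Sigma_2=\Sigma$, and let the other label sets be singletons. We may take
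\[ M=(2|W|+1)^{2n}|\Sigma|^{4n^2}. \]

Each unlabelled copy $S$ of $\m B$ in $\m W$ gives a pattern $P$ on $S^\sharp$, by transporting the labels of $\m B$. Let $\E_P$ consist of the relations under which the sets $S_0^\sharp$ are all equivalent, where $S_0$ ranges over the labelled copies of $\m A$ in $S$. For other patterns let $\E_P=\emptyset$. Each unlabelled copy of $\m A$ in $\m W$ gives a face in the same manner. So a colouring of the faces colours these copies, and the choice of $\m W$ shows that the target is $r$-unavoidable. Let $G$ be a good host of order $N=M^{O(1)}$.

The points of $\m C$ are the quadruples $(D,u,x,w)$, where $D$ is a class of $\m W$, $x\in D$, and $u,w\in[N]$. Order them lexicographically, and let the classes be determined by $(D,u)$. Map $C^\sharp$ to $I\times[N]$ by sending the class $(D,u)$ to $(D,u)$ and the point $(D,u,x,w)$ to $(x,w)$. If a subset of $C^\sharp$ of size $1$ or $2$ is mapped injectively to a transversal, give it the label of its image. Label the other such subsets arbitrarily.

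For $S\subseteq W$ and a transversal $v=\{(i,v_i):i\in S^\sharp\}$, put
\[ S^v=\{(D,v_D,x,v_x): x\in S,\ D\text{ the class of }x\}. \]
As a convex partition $S^v$ is isomorphic to $S$, and its labels are those that $G$ gives to $v$. Now colour the copies of $\m A$ in $\m C$. Give a transversal $v$ over $S^\sharp$ the colour of $S^v$ if this is a copy of $\m A$, and give all other transversals colour $0$. Since $G$ is good, some $S^v$ is a monochromatic copy of $\m B$.

We have $|C|=|W|N^2\leq|W|^{O(n)}2^{O(n^2)}$, and both bounds follow.
\end{proof}

Say that a class $\K$ is \emph{coded} if the hypotheses of Lemma \ref{lem:retract} hold with $\K'=\Q_\Sigma$ for some $\Sigma$. A coded class satisfies the bounds of Proposition \ref{prop:convex}.

To code a class we specify which labels $\Psi$ reads, each through a fixed surjection from $\Sigma$ onto the required finite set. The map $\Phi$ records these data and puts a fixed label everywhere else. When $\Psi$ ignores the partition, $\Phi$ uses a single class. In all the cases below, the relations among given points depend only on those points and their classes, so both maps preserve embeddings.

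\section{$I_\omega$, $\mathbb Q$, $T^\omega$, $\m S(2)$, $\m S(3)$ and the generic directed graph}\label{section:primitive}

The ages of $I_\omega^*$ and $\mathbb Q^*$ are the finite linear orders. Those of $\m S(2)^*$ and $\m S(3)^*$ are, up to quantifier-free interdefinability, the finite linear orders partitioned by two and by three unary predicates \cite{NVT}. The expansions of $T^\omega$ and of the generic directed graph have as ages all finite ordered tournaments and all finite ordered directed graphs.

In each case a member of the age is a linear order together with an arbitrary label on each point and on each pair, from fixed finite sets. All these ages are therefore coded.

\section{$\m T[I_m]$, $I_m[\m T]$, $\hat{\m T}$ and complete $m$-partite directed graphs}

\subsection*{Infinitely many infinite parts}
Let $\m T$ be infinite. A member of $\age(\m T[I_\omega]^*)$ is a convex partition whose set of classes carries a member of $\age(\m T^*)$. A member of $\age(I_\omega[\m T]^*)$ is a convex partition in which each class carries a member of $\age(\m T^*)$. A member of $\age((\omega*I_\omega)^*)$ is a convex partition with an arbitrary orientation of each pair of inequivalent points.

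In each case the partition is given by adjacency or by non-adjacency. By Section \ref{section:primitive}, the first age is coded by the labels on classes and on pairs of classes. The second is coded by the labels on points and on equivalent pairs. The third is coded by the labels on inequivalent pairs.

\subsection*{Finitely many infinite parts}
Let $m$ be finite. The expansions of $I_m[\m T]$ with $\m T$ infinite, of $m*I_\omega$ and of $C_3[I_\omega]$ name their parts by unary predicates and order them in a fixed way.

Here $\Psi$ ignores the given partition and reads the part of each point from its label. It orders the points first by their parts and then by the given order. For $I_m[\m T]$, it reads the structure of $\m T^*$ inside each part from the labels. For $m*I_\omega$, the label of a pair that meets two parts tells whether the arc agrees with the given order. For $C_3[I_\omega]$, the parts determine the arcs. These ages are thus coded.

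\subsection*{Finite parts}
It remains to treat $\m T[I_m]$ with $m$ finite and $\hat{\m T}$, both for infinite $\m T$, and $I_\omega[C_3]$. In these cases $\m F^*$ has universe $T\times[m]$, where $m=2$ for $\hat{\m T}$, and $m=3$ and $\m T=\mathbb Q$ for $I_\omega[C_3]$. It is ordered lexicographically, and unary predicates name the second coordinates.

We use the projection argument of \cite{JLNW}. Let $\bar{\m A},\bar{\m B}\in\age(\m T^*)$ be the projections of $\m A$ and $\m B$. The embeddings of $\m A$ into $\m F^*$ are exactly the maps $(x,i)\mapsto(f(x),i)$, where $f$ embeds $\bar{\m A}$ into $\m T^*$. The same holds for $\m B$. Consequently, if $\bar{\m C}\rightarrow(\bar{\m B})^{\bar{\m A}}_r$, then the substructure on $\bar C\times[m]$ is a witness for $\m A$ and $\m B$. Since $|\bar A|\leq k$ and $\age(\m T^*)$ is coded, the required bounds follow.

\section{Semigeneric}

The expansion of \cite{JLNW} adds a linear order for which the parts are intervals, and a binary relation $R$ on points in different parts. The relation $R(x,u)$ records whether $u$ receives an arc from an imaginary point $t_D$ in the part $D$ of $x$. The arcs between imaginary points follow the order. Thus $R(x,u)$ depends only on $D$ and $u$, and we write it as $R(D,u)\in\{0,1\}$. As shown in \cite{JLNW}, these values can be prescribed arbitrarily.

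They determine the arcs. Let $x\in D$ and $u\in D'$, where $D<D'$. The number of arcs from $\{x,t_D\}$ to $\{u,t_{D'}\}$ is even. So there is an arc from $x$ to $u$ exactly when
\[ R(D,u)+R(D',x)\equiv1\pmod2, \]
and otherwise there is an arc from $u$ to $x$.

The age of the expansion is therefore coded by the labels on the pairs $\{D,u\}$, where $D$ is a class and $u$ is a point outside it. This completes the proof of Theorem \ref{thm:main}.

\section{Conclusion}\label{section:conclusion}

For every directed graph in the table below, and for all fixed $k\geq3$ and $r\geq4$, the Ramsey function of $\age(\m F^*)$ is $t_k(\Theta(n))$.

\begin{center}
\begin{tabular}{|p{0.47\textwidth}|p{0.40\textwidth}|}
\hline
Infinite directed graph $\m F$ & Data describing $\age(\m F^*)$\\
\hline\hline
$I_\omega$, $\mathbb Q$, $\m S(2)$, $\m S(3)$, $T^\omega$, generic directed graph & labels on points and pairs\\
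\hline
$I_m[\m T]$, $m*I_\omega$ ($m<\omega$), $C_3[I_\omega]$ & the same, with the parts as labels\\
\hline
$\m T[I_m]$ ($m<\omega$), $\hat{\m T}$, $I_\omega[C_3]$ & projection to an expanded tournament\\
\hline
$\m T[I_\omega]$, $I_\omega[\m T]$ ($\m T$ infinite), $\omega*I_\omega$ & convex partition with labels\\
\hline
semigeneric & convex partition with labels on class--point pairs\\
\hline
\end{tabular}
\end{center}

\medskip

Three questions remain. For $k=2$, our bounds $2^{\Omega(n)}$ and $2^{O(n^2)}$ differ in the exponent. For two or three colours, the order of $R_k(n;r)$ is itself a classical open problem, although Theorem \ref{thm:random} ties the structural numbers to it whatever the answer.

Finally, Theorem \ref{thm:main} does not cover $\mathcal P$, $\mathcal P(3)$, the generic $I_{m+1}$-free directed graphs with $m\geq2$, or the $\mathcal T$-generic directed graphs that omit a tournament on at least three vertices. The lower bound holds for them as well. However, Step 3 of the proof of Theorem \ref{thm:transfer} needs labels that are almost independent, and such labels create the forbidden configurations. We do not know whether $t_k(O(n))$ is an upper bound in these cases.

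\end{document}
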